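\documentclass{amsart}
\usepackage{amsthm, amssymb, amsmath, a4wide}
\usepackage{hyperref}

\newcommand{\cc}{\mathbb{C}}
\newcommand{\pp}{\mathbb{P}}
\newcommand{\qq}{\mathbb{Q}}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\zz}{\mathbb{Z}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\In}{in}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{proclaim}{Claim}[thm]
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{notation}[thm]{Notation}
\newtheorem{question}[thm]{Question}
\newtheorem{rem}[thm]{Remark}

\title{Compactifications of $\cc^n$ with no compact curve through a general point}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 32J05; Secondary 32J10, 32J18}

\begin{document}

\begin{abstract}
We show that a nonsingular analytic compactification of $\cc^n$ need not be uniruled. For every $n\geq 4$ we construct one in which no proper compact subvariety of positive dimension passes through a general point. It arises by two blow-ups from a compact manifold which has only finitely many irreducible subvarieties of positive dimension and no rational curves. The same differentiable manifold also underlies a rationally connected compactification of $\cc^n$, so uniruledness of compactifications is not a topological property. The construction compactifies a principal $\cc$-bundle over a Loeb--Nicolau manifold in such a way that every coordinate function has positive winding number at infinity.
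\end{abstract}

\maketitle

\section{Introduction}\label{sec-intro}

A \emph{compactification} of $\cc^n$ is a connected compact complex manifold $\bar X$ together with a closed analytic subset, the \emph{boundary}, whose complement is biholomorphic to $\cc^n$. Their study goes back to a problem of Hirzebruch \cite{hirzebruch}. In dimension two they are all rational surfaces (Kodaira \cite{kodaira}, Morrow \cite{morrow}). If normal singularities are allowed, then a compactification of $\cc^2$ can fail to be algebraic. Mondal \cite{mondal} proved that when the boundary is irreducible, algebraicity is decided by curves: it holds iff some algebraic curve with one place at infinity avoids a distinguished boundary point. His non-algebraic surfaces are still bimeromorphic to $\pp^2$.

In higher dimensions the classification results that we know assume algebraicity or a K\"ahler condition, or restrict the dimension and the boundary (see \cite{brenton-morrow}, \cite{peternell-schneider}). For instance, Li and Zhou \cite{li-zhou} proved that $\bar X\cong\pp^n$ if the boundary is a K\"ahler submanifold. One part of the two dimensional theory holds with no hypothesis at all: the plurigenera of every compactification of $\cc^n$ vanish \cite{kodaira}. For K\"ahler or Moishezon compactifications, the same reasoning combined with \cite{bdpp} produces a rational curve through every point (Remark \ref{uniruled-remark}). The weakest geometric form of the Kodaira--Morrow theorem that one could hope for in general is therefore a positive answer to the following question.

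\begin{question}\label{main-question}
Is every compactification of $\cc^n$ uniruled? Does at least \emph{some} compact curve pass through its general point?
\end{question}

We show that for every $n\geq 4$ the answer is negative, even if the curve is replaced by an arbitrary proper subvariety of positive dimension (Theorem \ref{main-thm}). In our examples every such subvariety lies in the boundary or in the closure of the hypersurface
\[
x_1x_2\prod_{j=3}^n(1+x_1x_2y_j)=0,
\]
where $(x_1,x_2,y_3,\ldots,y_n)$ are coordinates on $\cc^n$. Thus $\cc^n$ is a Zariski open subset both of $\pp^n$ and of a \emph{simple} manifold\footnote{A compact complex manifold is called \emph{simple} if no proper compact subvariety of positive dimension passes through its very general point.}. The examples are bimeromorphic to manifolds whose subvarieties we can list completely, and in which every curve is elliptic (Theorem \ref{list-thm}).

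Absence of curves is a much stronger condition than absence of meromorphic functions, and our construction displays the difference. It depends on an integer $k$, and for every $k$ the only meromorphic functions are the constants. However, the compactification is rationally connected for $k<0$, has exactly one curve through a general point for $k=0$, and is simple for $k>0$. All even values of $k$ give the same differentiable manifold (Theorem \ref{sign-thm}).

The construction has three ingredients. The first is a family of complex structures on products of two odd dimensional spheres, due to Calabi and Eckmann \cite{calabi-eckmann} and Loeb and Nicolau \cite{loeb-nicolau-1}. Such a manifold $M$ is a quotient of $P=(\cc^a\setminus\{0\})\times(\cc^b\setminus\{0\})$ by a linear action of $\cc$. The second is a compactification of $P$ by a copy of $M$. For $a=b=1$ this goes back to the classical compactifications of $(\cc^*)^2$ by an elliptic curve, namely Serre's ruled surface and the non-diagonal Hopf surfaces (see \cite{suzuki}, and \cite{sankaran}, where the latter observation is attributed to Igusa). The third is an affine modification in the sense of \cite{kaliman-zaidenberg}. If $a,b\geq 2$, then one passes from $P$ to $\cc^{a+b}$ by blowing up over a \emph{single point} and deleting two coordinate hyperplanes. Points and coordinate hyperplanes remain analytic in the compactification of $P$, so this operation extends to it.

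\begin{rem}\label{credit-remark}
Our compactifications of $P$ are non-diagonal deformations of manifolds of the type introduced in \cite{lopez-verjovsky} and \cite{meersseman}. In the diagonal case, meromorphic functions were studied in \cite{loeb-nicolau-1}, \cite{meersseman} and \cite{thiella}, and Panov, Ustinovskiy and Verbitsky \cite{puv} proved that a generic moment-angle manifold has only coordinate subvarieties. We borrow two ideas from this theory: the use of an exact transverse K\"ahler form (\cite{loeb-nicolau-2}, \cite{puv}), and the constancy of a Gauss map on a subvariety without meromorphic functions \cite{puv}. In particular, Proposition \ref{M-prop} is essentially known, and we prove it for completeness.
\end{rem}

\begin{rem}
The boundary of our examples has three components. The method does not reach $n=3$, and it says nothing about compactifications with irreducible boundary.
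\end{rem}

\subsection{Organization}
Section \ref{example-section} explains the mechanism on two examples in dimension four. Section \ref{background-section} contains the construction and the standard facts that we use, and the results are stated in Section \ref{result-section}. In Section \ref{prep-section} we justify the construction and study subvarieties. The proofs are completed in Section \ref{proof-section}.

\section{Uniruled and non-uniruled compactifications which are diffeomorphic}\label{example-section}

Let $P:=\{w\in\cc^4:(w_1,w_3)\neq 0,\ (w_2,w_4)\neq 0\}$ and $\xi:=(1,-i,\sqrt2,-i\sqrt2)$. For $k=\pm2$ let $Q_k$ be the quotient of $(\cc^2\setminus\{0\})\times P$ by the transformations
\[
(z_1,z_2,w_1,\ldots,w_4)\mapsto\bigl(t(z_1+sz_2),\ tz_2,\ t^{-k}e^{s\xi_1}w_1,\ldots,t^{-k}e^{s\xi_4}w_4\bigr),\qquad (t,s)\in\cc^*\times\cc.
\]
We will see that $Q_k$ is a compact complex manifold diffeomorphic to $S^2\times S^3\times S^3$. The invariant functions
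\[
W_j:=z_2^k\,w_j\,e^{-\xi_jz_1/z_2},\qquad 1\leq j\leq 4,
\]
identify the complement of the divisor $M:=\{z_2=0\}$ with $P$. The map
\[
\cc^4\to P,\qquad (x_1,x_2,y_3,y_4)\mapsto(x_1x_2,\ x_1x_2^2,\ 1+x_1x_2y_3,\ 1+x_1x_2y_4)
\]
is birational and sends $\{x_1x_2=0\}$ to the point $(0,0,1,1)$. After two blow-ups over that point it becomes an open embedding, and $Q_k$ becomes a compactification $\bar X_k$ of $\cc^4$.

If $k=-2$, then substituting general quadratic forms in $(z_1,z_2)$ for $w_1,\ldots,w_4$ defines a map $\pp^1\to Q_k$. These rational curves join any two general points.

If $k=2$, then no compact curve meets the torus $(\cc^*)^4\subseteq P$. Indeed, although $W_1$ has an essential singularity along $M$, the form $dW_1/W_1$ is meromorphic on $Q_k$, and its residues along its two polar divisors are $2$ and $1$. A compact curve cannot lie in $P$, so it meets $M$. The residues of $dW_1/W_1$ on a curve meeting the torus would therefore have a positive sum, which is impossible.

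\section{Background}\label{background-section}

A \emph{subvariety} is an irreducible closed analytic subset. Apart from resolution of singularities and of indeterminacies, we use the following standard facts.
\begin{itemize}
\item The quotient of a complex manifold by a free and proper holomorphic action of a complex Lie group is a complex manifold, and the quotient map is a holomorphic principal bundle.
\item If a holomorphic vector field is tangent to a closed analytic set on a dense subset of its smooth locus, then its flow preserves that set.
\item An exact smooth form of degree $2d>0$ has integral zero over every compact subvariety of dimension $d$ (Lelong).
\item A meromorphic function on the complement of an analytic subset of codimension at least two in a complex manifold extends meromorphically (Levi).
\item A continuous map $(h_1,h_2):[-R,R]^2\to\rr^2$ has a zero if, for $l=1,2$, the function $\pm h_l$ is positive on the side where the $l$-th coordinate is $\pm R$ (Poincar\'e--Miranda).
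\end{itemize}

\subsection{The manifolds $Q_k$}

\begin{notation}\label{weights}
Let $n\geq2$ and let $\{1,\ldots,n\}=I\sqcup J$ with $I$ and $J$ nonempty. Fix positive real numbers $\lambda_1,\ldots,\lambda_n$ such that each of the two families $(\lambda_j)_{j\in I}$ and $(\lambda_j)_{j\in J}$ is linearly independent over $\qq$. Set
\[
\xi_j:=\begin{cases}\lambda_j&\text{if } j\in I,\\ -i\lambda_j&\text{if } j\in J.\end{cases}
\]
Then $\xi_1,\ldots,\xi_n$ are linearly independent over $\qq$. For $w\in\cc^n$ we denote by $w_I$ and $w_J$ its two blocks of coordinates, and we write $e^{s\xi}w:=(e^{s\xi_1}w_1,\ldots,e^{s\xi_n}w_n)$. Finally,
\[
T:=(\cc^*)^n,\qquad P:=\{w\in\cc^n: w_I\neq0,\ w_J\neq0\},\qquad \Omega:=(\cc^2\setminus\{0\})\times P.
\]
\end{notation}

\begin{defn}\label{Q-defn}
For $k\in\zz$, let $G:=\cc^*\times\cc$ act on $\Omega$ by
\begin{equation}\label{action}
(t,s)\cdot(z_1,z_2,w):=\bigl(t(z_1+sz_2),\ tz_2,\ t^{-k}e^{s\xi}w\bigr).
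\end{equation}
We set $Q_k:=\Omega/G$. We write $M$ for the image of $\{z_2=0\}$ in $Q_k$, and $D_j$ for the image of $\{w_j=0\}$.
\end{defn}

By Lemma \ref{quotient-lemma} below, $Q_k$ is a connected compact complex manifold of dimension $n$, and $\Omega\to Q_k$ is a principal $G$-bundle. In particular $M+D_1+\cdots+D_n$ has simple normal crossings. The map
\begin{equation}\label{W-eqn}
W(z,w):=z_2^k\,e^{-(z_1/z_2)\xi}\,w
\end{equation}
is $G$-invariant. It induces a biholomorphism $Q_k\setminus M\to P$, with inverse $w\mapsto[0,1,w]$. From now on we use it to regard $P$ and $T$ as open subsets of $Q_k$, with coordinates $W_1,\ldots,W_n$. Then $D_j\cap P=\{W_j=0\}$, and $T$ is the complement of $M\cup D_1\cup\cdots\cup D_n$.

The subgroup of $G$ which fixes $z=(1,0)$ is $\{1\}\times\cc$. Hence
\begin{equation}\label{q-eqn}
q:P\to M,\qquad q(w):=[1,0,w],
\end{equation}
is a principal $\cc$-bundle for the action $w\mapsto e^{s\xi}w$. This exhibits $M$ as one of the manifolds of \cite{loeb-nicolau-1}.

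\begin{defn}\label{strata-defn}
A subset $S\subseteq\{1,\ldots,n\}$ is \emph{admissible} if it meets both $I$ and $J$. For admissible $S$, let $Q_k^S\subseteq Q_k$ be the submanifold on which $w_j=0$ for all $j\notin S$, and let $M^S:=M\cap Q_k^S$.
\end{defn}

The pair $(Q_k^S,M^S)$ is the result of applying Definition \ref{Q-defn} to the partition $S=(S\cap I)\sqcup(S\cap J)$. In particular $Q_k^S$ and $M^S$ are connected, of dimensions $|S|$ and $|S|-1$.

\subsection{The manifolds $\bar X_k$}

\begin{defn}\label{X-defn}
Let $n\geq4$, let $I$ consist of the odd indices and let $J$ consist of the even ones. Then $p:=(0,0,1,\ldots,1)$ belongs to $P\cap D_1\cap D_2$. Blow up $Q_k$ at $p$, and then blow up the intersection of the exceptional divisor with the strict transform of $D_2$. We denote the composition by
\[
\pi:\bar X_k\to Q_k,
\]
and we denote by $B\subseteq\bar X_k$ the union of the strict transforms of $M$, $D_1$ and $D_2$.
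\end{defn}

The manifold $\bar X_k$ is compact, and $\pi$ is an isomorphism over $Q_k\setminus\{p\}$. We write $\bar X_k(\lambda)$ and $Q_k(\lambda)$ when the dependence on $\lambda=(\lambda_1,\ldots,\lambda_n)$ matters.

\section{Main results}\label{result-section}

\begin{thm}[Answer to Question \ref{main-question} for $n\geq4$]\label{main-thm}
Let $n\geq4$.
\begin{enumerate}
\item\label{is-compactification} For every $k\in\zz$, the divisor $B$ has simple normal crossings and three components, and $\bar X_k\setminus B\cong\cc^n$. In suitable coordinates $(x_1,x_2,y_3,\ldots,y_n)$ on $\bar X_k\setminus B$, the map $\pi$ is given by
\begin{equation}\label{chart}
W_1=x_1x_2,\qquad W_2=x_1x_2^2,\qquad W_j=1+x_1x_2y_j\quad(3\leq j\leq n).
\end{equation}
\item\label{is-simple} Let $k\geq1$, and let $V\subseteq\bar X_k$ be a subvariety with $0<\dim V<n$. Then $V\cap\cc^n$ is contained in the hypersurface $x_1x_2\prod_{j=3}^n(1+x_1x_2y_j)=0$.
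\item\label{no-rational} If $k\geq1$, then every rational curve on $\bar X_k$ lies in $\pi^{-1}(p)$.
\end{enumerate}
In particular, $\cc^n$ has a nonsingular compactification which is simple, and hence not uniruled.
\end{thm}

Assertions \eqref{is-simple} and \eqref{no-rational} come from a complete description of the subvarieties of $Q_k$.

\begin{thm}\label{list-thm}
Let $n\geq2$ and $k\geq1$. The subvarieties of $Q_k$ of positive dimension are precisely the manifolds $Q_k^S$ and $M^S$ with $S$ admissible. In particular, the only compact irreducible curves on $Q_k$ are the elliptic curves
\[
M^{\{\alpha,\beta\}}\cong\cc\big/\bigl(\zz+i\tfrac{\lambda_\beta}{\lambda_\alpha}\zz\bigr),\qquad\alpha\in I,\ \beta\in J.
\]
\end{thm}

\begin{cor}\label{moduli-cor}
Fix $n\geq4$ and $k\geq1$, and normalize the weights by $\lambda_1=1$. For each $\lambda$ there are only finitely many $\lambda'$ such that $\bar X_k(\lambda')$ is bimeromorphic to $\bar X_k(\lambda)$. Consequently $\cc^n$ has continuum many pairwise non-bimeromorphic simple compactifications.
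\end{cor}

The last result shows that the curves on a compactification of $\cc^n$ are controlled neither by its topology nor by its field of meromorphic functions.

\begin{thm}\label{sign-thm}
Let $n\geq4$.
\begin{enumerate}
\item\label{diffeo} The manifolds $\bar X_k$ with $k$ even are pairwise diffeomorphic.
\item\label{no-functions} For every $k$, all meromorphic functions on $\bar X_k$ are constant.
\item\label{trichotomy} If $k<0$, then two general points of $\bar X_k$ lie on a rational curve. If $k=0$, then a general point lies on exactly one compact irreducible curve, and this curve is rational. If $k>0$, then a general point lies on no compact curve.
\end{enumerate}
\end{thm}

\begin{rem}\label{uniruled-remark}
We recall why Question \ref{main-question} has a positive answer if $\bar X$ is K\"ahler or Moishezon. A singular metric of semipositive curvature on $K_{\bar X}$ would define a bounded volume form on $\bar X$. Its density on $\cc^n$ would be $e^\varphi$ with $\varphi$ plurisubharmonic, and such a function has infinite integral by the mean value inequality. So $K_{\bar X}$ is never pseudoeffective. If $\bar X$ is Moishezon, then the canonical class of a nonsingular projective modification is not pseudoeffective either, and $\bar X$ is uniruled by \cite{bdpp}. If $\bar X$ is K\"ahler, then $H^2(\bar X,\cc)$ is spanned by boundary divisors, so that $h^{2,0}=0$ and $\bar X$ is projective.
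\end{rem}

\begin{rem}
The form $dz_1\wedge dz_2\wedge dw_1\wedge\cdots\wedge dw_n/(z_2^2w_1\cdots w_n)$ is $G$-invariant, so $-2M-\sum_jD_j$ is a canonical divisor of $Q_k$. The function $z_2^kw_j$ transforms by the null-homotopic character $e^{s\xi_j}$ of $G$, so $kM+D_j$ is homologous to zero. Hence $K_{Q_k}$ is homologous to $(nk-2)M$. It follows that for $k\geq1$ the canonical class of $\bar X_k$ is homologous to an effective divisor, even though all its plurigenera vanish.
\end{rem}

\section{Some preparatory results}\label{prep-section}

Throughout this section $n\geq2$, and $I,J,\lambda$ are as in Notation \ref{weights}. All norms are Euclidean.

\subsection{The quotient}
To identify the differentiable type of $Q_k$ later, we place \eqref{action} in a family. Let $\Delta:=\{\epsilon\in\cc:|\epsilon|<2\}$, and let $G$ act on $\Omega\times\Delta$ by
\begin{equation}\label{family-action}
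(t,s)\cdot(z,w,\epsilon):=\bigl(t\,u_{\epsilon s}z,\ t^{-k}e^{s\xi}w,\ \epsilon\bigr),\qquad u_c(z_1,z_2):=(z_1+cz_2,z_2).
\end{equation}
Set $K:=\{(z,w)\in\Omega:|z|=|w_I|=|w_J|=1\}$.

\begin{lemma}\label{quotient-lemma}
The action \eqref{family-action} is free and proper, and every orbit meets $K\times\Delta$. Consequently $(\Omega\times\Delta)/G\to\Delta$ is a proper holomorphic submersion of complex manifolds, whose fiber over $1$ is $Q_k$.
\end{lemma}

\begin{proof}
The operators $u_{\epsilon s}$ and $u_{\epsilon s}^{-1}$ have norm at most $1+2|s|$, so that
\begin{equation}\label{slow}
\bigl|\log|u_{\epsilon s}z|-\log|z|\bigr|\leq\log(1+2|s|).
\end{equation}
Let $m:=\min_j\lambda_j$. We have $|e^{s\xi_j}|=e^{\lambda_j\re s}$ for $j\in I$ and $|e^{s\xi_j}|=e^{\lambda_j\im s}$ for $j\in J$. Therefore
\begin{equation}\label{fast}
\begin{aligned}
\pm\bigl(\log|(e^{s\xi}w)_I|-\log|w_I|\bigr)&\geq m\,|\re s| &&\text{if } \pm\re s\geq0,\\
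\pm\bigl(\log|(e^{s\xi}w)_J|-\log|w_J|\bigr)&\geq m\,|\im s| &&\text{if } \pm\im s\geq0.
\end{aligned}
\end{equation}

Assume that a point and its image under $(t,s)$ both lie in a fixed compact subset of $\Omega\times\Delta$. By \eqref{slow} and \eqref{fast} there is a constant $C$, depending only on that subset and on $k$, such that
\[
\bigl|\log|t|\bigr|\leq\log(1+2|s|)+C,\qquad m\max\{|\re s|,|\im s|\}\leq|k|\,\bigl|\log|t|\bigr|+C.
\]
These inequalities bound $|s|$ and $|\log|t||$, so the action is proper. In particular, stabilizers are compact subgroups of $G$, and so they are contained in $\{s=0\}$. Since $tz=z$ forces $t=1$, the action is free.

Now fix $(z,w,\epsilon)$. Put $t(s):=|u_{\epsilon s}z|^{-1}$ and
\[
h_1(s):=\log\bigl|t(s)^{-k}(e^{s\xi}w)_I\bigr|,\qquad h_2(s):=\log\bigl|t(s)^{-k}(e^{s\xi}w)_J\bigr|.
\]
Consider the square $|\re s|,|\im s|\leq R$. On its side $\re s=\pm R$, inequalities \eqref{slow} and \eqref{fast} give
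\[
\pm h_1\geq mR-|k|\log(1+4R)-C',
\]
with $C'$ independent of $R$. The same bound holds for $\pm h_2$ on the side $\im s=\pm R$. For large $R$, the Poincar\'e--Miranda theorem yields $s$ with $h_1(s)=h_2(s)=0$. Then $(t(s),s)$ moves our point into $K\times\Delta$. Since $K$ is compact, the last assertion follows.
\end{proof}

\subsection{Subvarieties of $M$}
Define smooth functions $\rho_I,\rho_J:P\to\rr$ implicitly by
\begin{equation}\label{rho-defn}
\sum_{j\in I}|w_j|^2e^{-2\lambda_j\rho_I}=1,\qquad\sum_{j\in J}|w_j|^2e^{-2\lambda_j\rho_J}=1,
\end{equation}
and consider the holomorphic vector fields
\[
e_I:=\sum_{j\in I}\lambda_jw_j\frac{\partial}{\partial w_j},\qquad e_J:=\sum_{j\in J}\lambda_jw_j\frac{\partial}{\partial w_j},\qquad e_\xi:=e_I-ie_J.
\]
The orbits of $e_\xi$ are the fibers of the map $q$ from \eqref{q-eqn}.

\begin{lemma}\label{form-lemma}
The form $i\partial\bar\partial(\rho_I+\rho_J)$ on $P$ is semipositive, and its kernel at each point is spanned by $e_I$ and $e_J$. It equals $q^*\omega$ for an exact form $\omega$ on $M$.
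\end{lemma}

\begin{proof}
Set $\omega_I:=i\partial\bar\partial\rho_I$ and $\omega_J:=i\partial\bar\partial\rho_J$. The flow of $e_I$ for complex time $\sigma$ adds $\re\sigma$ to $\rho_I$. Hence $\partial\rho_I(e_I)=1/2$. Applying $\bar\partial$ to this identity shows that $e_I$ lies in the kernel of $\omega_I$. Regard $\rho_I$ as a function on $\cc^I\setminus\{0\}$. By \eqref{rho-defn} its sublevel sets are punctured ellipsoids, whose boundaries are strictly pseudoconvex. So $\omega_I$ is positive definite on the hyperplane $\ker\partial\rho_I\subseteq\cc^I$, which is complementary to $e_I$. The same statements hold for $J$, and the first assertion follows.

The $(1,0)$-form $\theta:=\partial\rho_I-i\,\partial\rho_J$ is invariant under the flow of $e_\xi$, because this flow changes $\rho_I$ and $\rho_J$ by constants. Moreover $\theta(e_\xi)=\frac12+(-i)^2\frac12=0$. So $\theta$ descends to $M$. Since $d\theta=i\omega_I+\omega_J$, and $\omega_I,\omega_J$ are real, we may take $\omega:=d(\re\theta+\im\theta)$.
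\end{proof}

\begin{prop}[cf.\ \cite{loeb-nicolau-2}, \cite{puv}]\label{M-prop}
Let $V\subseteq M$ be a subvariety of positive dimension which is contained in none of the $D_j$. Then $V=M$.
\end{prop}

\begin{proof}
Let $d:=\dim V$. Since $\omega$ is exact, $\int_V\omega^d=0$. Since $\omega$ is semipositive, $\omega^d$ vanishes on the smooth locus of $V$, and every tangent space of this locus contains a nonzero vector from the kernel of $\omega$. Therefore, at each smooth point of $\tilde V:=q^{-1}(V)$, the tangent space contains $e_\xi$ and a vector of $\cc e_I+\cc e_J$ which is not proportional to $e_\xi$. So $e_I$ and $e_J$ are tangent to $\tilde V$, and their flows preserve $\tilde V$.

By Kronecker's theorem and the hypothesis on $\lambda$, the flows of $e_I$ and $e_J$ for imaginary times generate a dense subgroup of $(S^1)^n$. As $\tilde V$ is closed in $P$, it is invariant under $(S^1)^n$. By assumption it contains a point of $T$, and hence the $(S^1)^n$-orbit of this point. This orbit is totally real of real dimension $n$, so the local equations of $\tilde V$ vanish identically near it. Since $P$ is connected, $\tilde V=P$.
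\end{proof}

\subsection{Subvarieties which meet the torus}
Let $\eta_j:=dW_j/W_j$ for $1\leq j\leq n$. These forms trivialize the cotangent bundle of $T$.

\begin{lemma}\label{residue-lemma}
Each $\eta_j$ extends to a meromorphic $1$-form on $Q_k$. Let $\gamma$ be a holomorphic map from a disc to $Q_k$ which sends the punctured disc into $T$. Let $\mu$ and $\nu_j$ be the multiplicities of $\gamma^*M$ and $\gamma^*D_j$ at $0$.
\begin{enumerate}
\item\label{residue} The residue of $\gamma^*\eta_j$ at $0$ is $k\mu+\nu_j$.
\item\label{double-pole} If $\mu>0$ and $\sum_jc_j\gamma^*\eta_j=0$ for some $c\in\cc^n$, then $\sum_jc_j\xi_j=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
A local holomorphic section of $\Omega\to Q_k$ turns $z_1,z_2,w_1,\ldots,w_n$ into local holomorphic functions on $Q_k$, with $z_2$ and $w_j$ being local equations of $M$ and $D_j$. By \eqref{W-eqn},
\[
\eta_j=k\,\frac{dz_2}{z_2}+\frac{dw_j}{w_j}-\xi_j\,d\Bigl(\frac{z_1}{z_2}\Bigr).
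\]
So $\eta_j$ is meromorphic. The last term is the differential of a meromorphic function and has no residue, which proves \eqref{residue}. If $\mu>0$, then $z_1(\gamma(0))\neq0$, and $\gamma^*d(z_1/z_2)$ has a pole of order $\mu+1\geq2$. The other terms have at most simple poles, and \eqref{double-pole} follows.
\end{proof}

The next proposition is the central step, and it is where the sign of $k$ enters.

\begin{prop}\label{Q-prop}
Let $k\geq1$, and let $V\subseteq Q_k$ be a subvariety of positive dimension which meets $T$. Then $V=Q_k$.
\end{prop}

\begin{proof}
Among all such subvarieties choose $V$ of the smallest dimension $d$. It suffices to prove that this $V$ is $Q_k$. Note that $V$ meets $M$, since $Q_k\setminus M=P$ is an open subset of $\cc^n$. Let $\sigma:V'\to V$ be a resolution of singularities. We denote the pullback of $\eta_j$ to $V'$ by $\eta_j'$. It is a meromorphic form, because $V$ meets $T$.

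\begin{proclaim}\label{not-curve}
$d\geq2$.
\end{proclaim}

\begin{proof}
Otherwise $V'$ is a compact Riemann surface. By Lemma \ref{residue-lemma}\eqref{residue}, all residues of $\eta_1'$ are non-negative, and the residue at a point of $\sigma^{-1}(M)$ is at least $k\geq1$. This contradicts the residue theorem.
\end{proof}

\begin{proclaim}\label{constant}
Every meromorphic function on $V'$ is constant.
\end{proclaim}

\begin{proof}
Let $f$ be a non-constant meromorphic function. After replacing $V'$ by a modification, we may assume that $f$ is a holomorphic map to $\pp^1$. Pick $v\in\sigma^{-1}(T)$ near which $\sigma$ is injective, and let $Z$ be an irreducible component through $v$ of the fiber $f^{-1}(f(v))$. By the proper mapping theorem, $\sigma(Z)$ is a subvariety of $Q_k$. It meets $T$ and has dimension $d-1$, which is positive by Claim \ref{not-curve}. This contradicts the choice of $V$.
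\end{proof}

\begin{proclaim}\label{tangent}
The vector field $e_\xi$ on $P$ is tangent to $V$ at every smooth point of $V\cap T$.
\end{proclaim}

\begin{proof}
The forms $\eta_1',\ldots,\eta_n'$ span the cotangent space at a general point of $V'$. Choose $d$ of them whose wedge product is nonzero. By Cramer's rule, each of the others is a linear combination of these with meromorphic coefficients. By Claim \ref{constant} the coefficients are constant. Hence the vector space
\[
A:=\Bigl\{c\in\cc^n:\sum_jc_j\eta_j'=0\Bigr\}
\]
has dimension $n-d$. At a smooth point of $V\cap T$, the common kernel of the forms $\sum_jc_j\eta_j$ with $c\in A$ has dimension $d$ and contains the tangent space of $V$. So it is equal to that tangent space.

Since $\sigma^{-1}(T)$ is the complement of a proper analytic subset of $V'$, there is a small holomorphic disc in $V'$ which is centered at a point of $\sigma^{-1}(M)$ and whose other points lie in $\sigma^{-1}(T)$. Lemma \ref{residue-lemma}\eqref{double-pole} then shows that $\sum_jc_j\xi_j=0$ for all $c\in A$. As $\eta_j(e_\xi)=\xi_j$, the claim follows.
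\end{proof}

By Claim \ref{tangent}, $V\cap P$ is invariant under the flow of $e_\xi$. Since $q:P\to M$ is a principal bundle for this flow, we have $V\cap P=q^{-1}(V_1)$ for a subvariety $V_1\subseteq M$ of dimension $d-1\geq1$. As $V$ meets $T$, no $D_j$ contains $V_1$. Proposition \ref{M-prop} gives $V_1=M$. Hence $V\supseteq P$, and $V=Q_k$.
\end{proof}

\section{Proof of the main results}\label{proof-section}

\begin{proof}[\bf Proof of Theorem \ref{list-thm}]
Let $V\subseteq Q_k$ be a subvariety of positive dimension, and let $S:=\{j:V\not\subseteq D_j\}$. The intersections $\bigcap_{j\in I}D_j$ and $\bigcap_{j\in J}D_j$ are empty, so $S$ is admissible. We have $V\subseteq Q_k^S$, and we apply the results of Section \ref{prep-section} to $Q_k^S$. If $V\subseteq M^S$, then $V=M^S$ by Proposition \ref{M-prop}. Otherwise $V$, being irreducible, is not contained in $M\cup\bigcup_{j\in S}D_j$. Then it meets the torus of $Q_k^S$, and $V=Q_k^S$ by Proposition \ref{Q-prop}.

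The one dimensional members of the list are the $M^{\{\alpha,\beta\}}$ with $\alpha\in I$ and $\beta\in J$. Taking logarithms in \eqref{q-eqn} gives
\[
M^{\{\alpha,\beta\}}\cong\cc^2\big/\bigl(2\pi i\,\zz^2+\cc\cdot(\lambda_\alpha,-i\lambda_\beta)\bigr).
\]
The linear form $(u,v)\mapsto(i\lambda_\beta u+\lambda_\alpha v)/(2\pi i\lambda_\alpha)$ identifies this quotient with $\cc/(\zz+i\frac{\lambda_\beta}{\lambda_\alpha}\zz)$.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{main-thm}]
After the first blow-up, the total transform of $M+D_1+D_2$ has simple normal crossings. The second center is the intersection of two of its components. So the total transform on $\bar X_k$ has simple normal crossings, and so does $B$. Since $|I|,|J|\geq2$, the divisors $M$, $D_1$ and $D_2$ are nonempty and connected. Thus $B$ has three components.

The set $\cc^n\setminus P$ is contained in $\{W_1W_2=0\}\setminus\{p\}$. Therefore we may compute $\bar X_k\setminus B$ by performing the same two blow-ups on $\cc^n$ and removing the strict transforms of $\{W_1=0\}$ and $\{W_2=0\}$. After the first blow-up, the complement of the strict transform of $\{W_1=0\}$ is an affine space with coordinates $(u,v,y_3,\ldots,y_n)$, where
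\[
W_1=u,\qquad W_2=uv,\qquad W_j=1+uy_j\quad(j\geq3).
\]
In this chart the exceptional divisor is $\{u=0\}$, and the strict transform of $\{W_2=0\}$ is $\{v=0\}$. The second center is irreducible and is not contained in the divisor that we have just removed, so the preimage of that divisor under the second blow-up is its strict transform. Hence $\bar X_k\setminus B$ is obtained from our chart by blowing up $\{u=v=0\}$ and removing the strict transform of $\{v=0\}$. The result is an affine space with coordinates $(x_1,x_2,y_3,\ldots,y_n)$, where $u=x_1x_2$ and $v=x_2$. This proves assertion \eqref{is-compactification}.

Now let $k\geq1$. By \eqref{chart}, the complement in $\cc^n$ of the hypersurface in assertion \eqref{is-simple} is $\pi^{-1}(T)$, and $\pi$ maps it isomorphically onto $T$. If $V$ met this set, then $\pi(V)$ would be a subvariety of $Q_k$ of dimension $\dim V$ which meets $T$. This is excluded by Proposition \ref{Q-prop}, and assertion \eqref{is-simple} follows.

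By Theorem \ref{list-thm}, every holomorphic map $\pp^1\to Q_k$ is constant. So a rational curve on $\bar X_k$ lies in a fiber of $\pi$, and the only fiber of positive dimension is $\pi^{-1}(p)$. This proves assertion \eqref{no-rational}.
\end{proof}

\begin{proof}[\bf Proof of Corollary \ref{moduli-cor}]
A bimeromorphic map between $\bar X_k(\lambda)$ and $\bar X_k(\lambda')$ induces a bimeromorphic map $f:Q_k(\lambda)\dashrightarrow Q_k(\lambda')$. Resolve its indeterminacies by a sequence of blow-ups with smooth centers. The fibers of the last blow-up are projective spaces, and $Q_k(\lambda')$ has no rational curves. So the resolved map is constant on these fibers, and it descends through that blow-up. By induction $f$ is holomorphic, and likewise so is $f^{-1}$. Therefore $f$ induces isomorphisms between the elliptic curves listed in Theorem \ref{list-thm}.

For $\tau>0$, the curve $\cc/(\zz+i\tau\zz)$ determines the set $\{\tau,1/\tau\}$. So, given $\lambda$, there are finitely many possibilities for each ratio $\lambda'_\beta/\lambda'_\alpha$ with $\alpha\in I$ and $\beta\in J$. Together with $\lambda_1'=1$, these ratios determine $\lambda'$.
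\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{sign-thm}]
We start with assertion \eqref{diffeo}. By Lemma \ref{quotient-lemma} and Ehresmann's theorem, $Q_k$ is diffeomorphic to the quotient of $\Omega$ by the action \eqref{family-action} with $\epsilon=0$. For this action the map $(\rr_{>0}\times\cc)\times K\to\Omega$ is a diffeomorphism. Indeed, one recovers the group element from the image point $(z,w)$ by the formulas $t=|z|$ and $s=\rho_I(t^kw)+i\rho_J(t^kw)$. Hence $Q_k$ is diffeomorphic to $K/S^1$, where $t\in S^1$ acts by $(z,w)\mapsto(tz,t^{-k}w)$.

Now $K/S^1$ is the fiber product over $\pp^1$ of the unit sphere bundles of $L^{\oplus|I|}$ and $L^{\oplus|J|}$, where $L$ is a line bundle of degree $-k$. If $k$ is even, then the underlying oriented real vector bundles on $S^2$ have rank at least $4$ and vanishing second Stiefel--Whitney class, so they are trivial. Thus $Q_k$ is diffeomorphic to $S^2\times S^{2|I|-1}\times S^{2|J|-1}$ for all even $k$.

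This product has an orientation reversing diffeomorphism. So for even $k$ and $k'$ there is a diffeomorphism $Q_k\to Q_{k'}$ which preserves the complex orientations. By the disc theorem (any two orientation preserving embeddings of a closed ball of full dimension in a connected manifold are ambient isotopic), we may assume that it is the identity, in the coordinates $W$, on a small ball around $p$. It then lifts to a diffeomorphism $\bar X_k\to\bar X_{k'}$.\\

For assertion \eqref{no-functions}, it suffices to show that a $G$-invariant meromorphic function $f$ on $\Omega$ is constant. The complement of $\Omega$ in $\cc^{n+2}$ has codimension at least two, so $f$ extends to $\cc^{n+2}$, on which $G$ acts linearly. The Zariski closure of $G$ in $GL_{n+2}(\cc)$ contains the unipotent and semisimple parts of the elements $(1,s)$. These are $(z,w)\mapsto(u_sz,w)$ and $(z,w)\mapsto(z,e^{s\xi}w)$. Since the $\xi_j$ are linearly independent over $\qq$, the closure contains all diagonal transformations of $w$. It therefore acts transitively on $\{z_2w_1\cdots w_n\neq0\}$, and every $G$-invariant \emph{rational} function is constant.

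If $f\neq0$, write its germ at the origin as a quotient of two power series, and let $\In(f)$ be the quotient of their lowest order homogeneous parts. This is a well defined homogeneous rational function. It is $G$-invariant, because the action is linear. Hence $\In(f)=c$ for some $c\in\cc^*$. If $f-c$ were nonzero, then $\In(f-c)$ would be a $G$-invariant homogeneous rational function of positive degree, which is impossible. So $f=c$.\\

It remains to prove assertion \eqref{trichotomy}. Since $\pi$ is an isomorphism over $Q_k\setminus\{p\}$, we may work on $Q_k$. The case $k>0$ follows from Proposition \ref{Q-prop}.

Let $k=0$. Then $[z,w]\mapsto q(w)$ is a holomorphic $\pp^1$-bundle $Q_0\to M$. Since $\dim M\geq3$, Proposition \ref{M-prop} shows that no compact curve in $M$ meets $q(T)$. So the only compact irreducible curve through a point of $T$ is the fiber of this bundle.

Finally let $k<0$, and let $(z,w)$ and $(z',w')$ be general points of $\Omega$. Since $|I|,|J|\geq2$, each of the pairs $\{z,z'\}$, $\{w_I,w_I'\}$ and $\{w_J,w_J'\}$ is linearly independent. Therefore
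\[
(a,b)\mapsto\bigl(az+bz',\ a^{-k}w+b^{-k}w'\bigr)
\]
maps $\cc^2\setminus\{0\}$ holomorphically into $\Omega$. It takes multiplication by $t\in\cc^*$ to the action of $(t,0)\in G$. So it descends to a holomorphic map $\pp^1\to Q_k$ whose image contains $[z,w]$ and $[z',w']$.
\end{proof}

\end{document}
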